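\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cores}{cor}\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\fo}{\mathfrak o}\newcommand{\fp}{\mathfrak p}
\newcommand{\hO}{\widehat O}\newcommand{\nr}{\mathrm{nr}}

\title[Severi--Brauer schemes of arbitrary degree]{Reduced norms and Chow groups of Severi--Brauer schemes of arbitrary degree over a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

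\begin{document}
\begin{abstract}
Let $F$ be the function field of a curve $C$ over a number field or a $p$-adic field, and let $A$ be any central simple $F$-algebra. We prove that $f\in F^*$ is a reduced norm from $A$ if and only if $(f)\cup[A]=0$ in $H^3(F,\Q/\Z(2))$. We deduce that $CH_0(X/C)$ is finite for every Severi--Brauer fibration $X\to C$, and we extend Gonz\'alez-Avil\'es's results on $CH^d(X)$ to composite degree.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is a number field or a non-archimedean local field of characteristic $0$, with ring of integers $\fo$. Let $C$ be a smooth projective geometrically integral $k$-curve and $F=k(C)$. For a proper morphism $X\to C$ put
\[
CH_0(X/C)=\ker[CH_0(X)\to CH_0(C)],\qquad CH^d(X)'=\ker[CH^d(X)\to CH^d(X_{\bar k})].
\]
For a field $E$ write $H^3(E)=H^3(E,\Q/\Z(2))$. Let $H^3_{\nr}(C)\subset H^3(F)$ be the group of classes with zero residue at all closed points of $C$.

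\subsection*{Previous results}
For a Severi--Brauer $C$-scheme $X$ of prime degree $p$, Gonz\'alez-Avil\'es \cite{GA} proved that $CH^d(X)'\simeq CH_0(X/C)$ for $2\le d\le p$. This holds over any perfect field of characteristic $\ne p$. He deduced that $CH^d(X)$ is finitely generated over number fields. The arithmetic input is Frossard's theorem \cite{Fr}, which follows work of Salberger: $CH_0(X/C)$ is finite when the generic fibre has \emph{squarefree} index. For $d=2$ and any index, finite generation follows from Colliot-Th\'el\`ene and Raskind \cite{CTR}.

The restriction on the index comes from the Merkurjev--Suslin criterion \cite{MS}: in squarefree index, $f$ is a reduced norm from $A$ if and only if $f\cup[A]=0$. In general index this fails over some fields of cohomological dimension $3$ (Merkurjev; see \cite[Remark 5.1]{CTPS}). Parimala, Preeti and Suresh \cite{PPS} proved it over $F$ when $k$ is local and the index is prime to the residue characteristic. Hu \cite{Hu} stated the expectation that this last condition can be dropped. The question for curves over global fields is raised in the introduction of \cite{PS}. I know of no earlier result on it for arbitrary index over a number field.

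\subsection*{New results}

\begin{main}\label{A}
For every central simple $F$-algebra $A$,
\[
\Nrd(A^*)=\{f\in F^*: f\cup[A]=0\text{ in }H^3(F)\}.
\]
\end{main}

There is no condition on the index, the residue characteristic, roots of unity or real places.

\begin{main}\label{B}
Let $X$ be a smooth projective integral $k$-variety, and let $X\to C$ be a morphism whose generic fibre $X_\eta$ is a Severi--Brauer variety with class $\alpha\in\Br(F)$. Then $CH_0(X/C)$ is finite. In particular, $CH_0(X)$ is finitely generated if $k$ is a number field. If $X$ is a Severi--Brauer scheme over $C$, then
\[
CH_0(X/C)\simeq \bigl(H^3_{\nr}(C)\cap (F^*\cup\alpha)\bigr)\big/(k^*\cup\alpha).
\]
\end{main}

Here $F^*\cup\alpha$ denotes the group of cup products $f\cup\alpha$.

\begin{main}\label{C}
Let $X$ be a Severi--Brauer $C$-scheme of any degree $n\ge2$ (relative dimension $n-1$), with generic class $\alpha\in\Br(F)$.
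\begin{enumerate}
\item Let $p$ be the least prime factor of $n$. For $2\le d\le p$ there is a canonical exact sequence of finite groups
\[
0\to CH_0(X/C)\to CH^d(X)'\to CH^d(X_\eta)_{\rm tors}.
\]
If $\per\alpha=\ind\alpha$, then $CH^d(X)'\simeq CH_0(X/C)$.
\item Let $k$ be a number field. Then $K_0(X)$ is finitely generated. So is $CH^d(X)$, provided that for each prime power $\ell^r$ exactly dividing $\ind\alpha$, either $\ell^r=4$ or $d$ is congruent modulo $\ell^r$ to one of $0,1,\dots,\ell$.
\end{enumerate}
\end{main}

For $n=p$, Theorem \ref{C} is the main theorem of \cite{GA} over our fields $k$. Part (2) covers, for every index, the case $d=n$ and all $d$ up to the least prime whose square divides the index. It covers \emph{all} $d$ when the index is squarefree or twice a squarefree number. We do not settle the remaining codimensions, for example $d=3$ in index $8$.

\subsection*{Method}
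We show that any failure of Theorem \ref{A} comes, by norms, from extensions that split a prescribed symbol algebra $D$. To do so, we first multiply $f$ by a reduced norm from $A$ so that it becomes uniformly close to $1$ on a compact set of bad valuations. We then write it as the reduced norm of a matrix over $D$ that is uniformly close to $1$, and apply Kato's Hasse principle to the eigenvalues.

Induction through norms is also the strategy of \cite{PPS}. Our gluing argument plays the role of field patching \cite{HHK}, but works over number fields. Its cut-off functions are reciprocals of a polynomial without roots. This device comes from the theory of holomorphy rings \cite{Ro}; see also \cite{ADF}.

\section{Conventions and quoted results}

A \emph{valuation} of $F$ means a Krull valuation $v$ that is nonnegative on $\fo$. Its ring is $O_v$, and $F_v$ is the \emph{henselization}. By Abhyankar's inequality, $v$ has rational rank at most $2$, and a nontrivial $v$ is of one of two kinds:
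\begin{itemize}
\item \emph{residually algebraic}: its residue field is algebraic over a finite field;
\item \emph{divisorial}: it is discrete of rank one, and its residue field is a global field or a local field of characteristic $0$.
\end{itemize}
A valuation of rank two is the composite of a divisorial valuation and a finite place of its residue field, so it is residually algebraic. Finite extensions of $F$, or of $F_v$, are again fields of the same type. We call a Brauer class \emph{indefinite} if every real closure splits it.

\smallskip\noindent\textbf{(Q1)} For $\alpha=[A]\in\Br(E)$ put
\[
N_\alpha(E)=\Nrd(A^*),\qquad R_\alpha(E)=\{f\in E^*:f\cup\alpha=0\},\qquad Q_\alpha(E)=R_\alpha(E)/N_\alpha(E).
\]
The group $N_\alpha(E)$ is generated by the norms from finite splitting fields of $\alpha$ \cite[\S2.6]{GS}. Field norms preserve $N_\alpha$ and $R_\alpha$. The groups $Q_\alpha(E)$ and $SK_1(A)$ are killed by $\ind\alpha$, and their $\ell$-primary parts inject under extensions of degree prime to $\ell$.

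\smallskip\noindent\textbf{(Q2)} (Merkurjev--Suslin \cite{MS}, Wang \cite{Wa}.) Let $E$ have characteristic $0$. Then $H^3(E)[m]=H^3(E,\mu_m^{\otimes2})$. If $\mu_\ell\subset E$, then $\Br(E)[\ell]$ is generated by symbols. If $A$ has prime index, then $Q_{[A]}(E)=0$ and $SK_1(A)=0$.

\smallskip\noindent\textbf{(Q3)} Let $K$ be a henselian discretely valued field of characteristic $0$, with uniformizer $\pi$ and residue field $\kappa$. If $\operatorname{char}\kappa=p>0$, assume $[\kappa:\kappa^p]=p$. A Brauer class is \emph{tame} if an unramified extension splits it, and \emph{wild} otherwise. The tame classes are uniquely of the form $a+(\chi,\pi)$ with $a\in\Br(\kappa)$ and $\chi\in H^1(\kappa,\Q/\Z)$. They include all classes whose order is invertible in $\kappa$.

There is a residue map $\partial:H^3(K)\to\Br(\kappa)$, compatible with unramified extensions, such that $\partial(g\cup a)=a$ for every uniformizer $g$. If $\operatorname{char}\kappa=p$, it is injective on $p$-primary torsion \cite[Theorem 3]{K82}. Since uniformizers generate $K^*$ and $\{g,-g\}=0$, for a unit $u$ we get
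\begin{equation}\label{res}
\partial\bigl(u(-\pi)^m\cup(a+(\chi,\pi))\bigr)=ma-(\chi,\bar u).
\end{equation}
A wild class of order $p$ is represented by a division algebra of degree $p$ whose residue algebra is a field of degree $p$ over $\kappa$ \cite[I, p.~337, Lemma 5]{K79}. Its ramification index is therefore $p$. These results pass from complete to henselian $K$, because completion does not change the absolute Galois group.

\smallskip\noindent\textbf{(Q4)} If $\cd_2E(\sqrt{-1})\le1$ and $j\ge2$, then a class in $H^j(E,\Z/2)$ that vanishes over all real closures is zero. Indeed, it is killed by a power of $(-1)$ \cite{Ar}, and multiplication by $(-1)$ is injective in degrees $\ge2$.

\smallskip\noindent\textbf{(Q5)} (Kato \cite[Theorem 0.8, Proposition 5.2]{K86}.) If $k$ is a number field, then $H^3(F)$ injects into $\prod_{\fp}H^3(k_\fp(C))$, where $\fp$ runs over all places. If $k$ is local, then the residue sequence
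\[
0\to H^3(F)\to\bigoplus_y\Br(\kappa(y))\to\bigoplus_x\Q/\Z
\]
is exact, where $y$ and $x$ run over the prime divisors and the closed points of a regular proper model of $C$. We use two consequences.
\begin{itemize}
\item[(H)] \emph{A class in $H^3(F)$ is zero if it vanishes over every real closure and over $F_v$ for every residually algebraic $v$.} This follows using (Q4) and the Hasse principle for $\Br(\kappa(y))$.
\item[(F)] \emph{The group $H^3_{\nr}(C)[m]$ is finite.} At a finite place, an unramified class is determined by its invariants on the branches through the singular points of the reduced special fibre. There are none in the case of good reduction. At a real place, it is determined by its values on the components of $C(\mathbb R)$.
\end{itemize}

\section{Henselian fields}

\begin{prop}\label{local}
Let $v$ be a nontrivial valuation of $F$, and let $K=F_v$.
\begin{enumerate}
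\item[(a)] $Q_\alpha(K)=0$ for every $\alpha\in\Br(K)$.
\item[(b)] If $v$ has rank two, then $SK_1(A)=0$ for every central simple $K$-algebra $A$.
\end{enumerate}
\end{prop}

For complete two-dimensional local fields, (a) is due to Kato \cite[II]{K79} and (b) is proved in \cite{Ma}. For tame classes and a global residue field of positive characteristic, (a) is in \cite{PPS,Hu}, and \cite{Hu} also treats wild classes of prime period. We prove all the cases we need.

\begin{lemma}\label{line}
Let $v$ be residually algebraic, let $K/F_v$ be algebraic, and let $\ell$ be a prime. Then $\cd_\ell K\le3$ and $\dim_{\mathbb F_\ell}H^3(K)[\ell]\le1$. Suppose moreover that $H^3(K)[\ell]\neq0$, or that the absolute Galois group of $K$ is pro-$\ell$. Then $\cores:H^3(L)\to H^3(K)$ is injective on $\ell$-primary torsion for every finite $L/K$.
\end{lemma}

\begin{proof}
The field $K$ contains the henselization $k_0$ of $k$ at a finite place. Put $G=\operatorname{Gal}(\bar k/k_0)$ and $M=(K\otimes_{k_0}\bar k)^*$. Tsen's theorem, the Hochschild--Serre spectral sequence and local Tate duality give $\cd_\ell K\le 3$ and
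\[
H^3(K,\mu_\ell^{\otimes2})=H^2(G,M/\ell\otimes\mu_\ell)=(M/\ell)_G.
\]
For $k'/k_0$ finite Galois and $x\in(K\otimes k')^*$, put $\nu(x)=v(N_{K\otimes k'/K}\,x)/[k':k_0]$. This defines a homomorphism $\nu:M\to v(K^*)\otimes\Q$.

Suppose $\nu(x)=0$. The group $G$ permutes the factors of $K\otimes k'$ transitively. So, without changing the class of $x$ in $M_G$, we may assume that $x$ equals $1$ in all factors but one. Then $x$ is a unit. Let $k''/k'$ be unramified of degree $\ell$. The residue fields are algebraic over a finite field, so $x$ is the norm of some $x'\in(K\otimes k'')^*$ by Hensel's lemma. Hence $x=x'^{\,\ell}$ in $M_G$.

Thus $(M/\ell)_G$ is a quotient of $\nu(M)/\ell$. The group $\nu(M)$ is torsion-free of rank at most $2$ and contains $\nu(\bar k^*)\simeq\Q$. This gives the bound on the dimension.

Corestriction is surjective on $H^3(-,\mu_\ell^{\otimes2})$ because $\cd_\ell K\le3$. It is therefore bijective if the target is nonzero. If the target is zero and the Galois group is pro-$\ell$, then $\cd_\ell K\le2$, so the source is zero too.
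\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(a)]
If $v$ is divisorial with local residue field, then $F_v$ is also the henselization at a valuation of rank two. By (Q1) we may work one prime at a time. So three cases remain.

\smallskip\emph{Case 1: $v$ is residually algebraic.} Replace $K$ by the fixed field of a Sylow pro-$\ell$ subgroup, and induct on the period. Let $\alpha\ne0$ and $f\in R_\alpha(K)$, and let $\beta$ be a multiple of $\alpha$ of order $\ell$.

Put $V=K^*/K^{*\ell}$. By Lemma \ref{line}, $\tau(x,y)=f\cup(x,y)$ is a bilinear form on $V$. The kernel of $\tau$ on $V\otimes V$ is spanned by the pure tensors it contains. Indeed, if a bilinear form $\tau'$ vanishes wherever $\tau$ does, then $\tau'(x,\cdot)$ is a multiple of $\tau(x,\cdot)$ for every $x$, and this forces $\tau'$ to be a multiple of $\tau$. Hence $\beta$ is a sum of symbols $\beta_i$ with $f\cup\beta_i=0$.

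By (Q2), $f=N_{K_1/K}(f_1)$ for a finite extension $K_1$ splitting $\beta_1$. Corestriction is injective, so $f_1\cup\alpha=0$ and $f_1\cup\beta_i=0$ for all $i$. Repeating, we get $f=N_{L/K}(g)$ with $\beta_L=0$ and $g\in R_\alpha(L)$. The period of $\alpha_L$ is smaller, so $g\in N_\alpha(L)$ and $f\in N_\alpha(K)$.

\smallskip\emph{Case 2: the residue field $\kappa$ is global and $\alpha=a+(\chi,\pi)$ is tame.} Let $f=u(-\pi)^m\in R_\alpha(K)$, with $u$ a unit. After multiplying by a power of $\pi^{\ind\alpha}$, we may assume $m\ge2$. By \eqref{res}, $ma=(\chi,\bar u)$.

Let $S$ be a finite set of places of $\kappa$ that contains the archimedean places and at least one finite place. Choose it so that outside $S$ the class $a$ is zero, $\chi$ is unramified and $\bar u$ is a unit. Choose $w_0\notin S$ at which $\chi$ is trivial. By strong approximation there is a monic $P\in\kappa[T]$ of degree $m$, with constant term $(-1)^m\bar u$, such that:
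\begin{itemize}
\item $P$ is integral outside $S\cup\{w_0\}$;
\item $P$ is separable and irreducible at each finite $w\in S$;
\item $P$ has at most one real root at each real $w$, unless $m$ is even and $\bar u<0$ at $w$.
\end{itemize}
The local conditions at $S$ are open and can be met. At a finite $w$, take the characteristic polynomial of a general element of reduced norm $\bar u$ in a division algebra of degree $m$ over $\kappa_w$. At an exceptional real place $w$, the element $f$ is negative for both orderings of $K$ above $w$. So $\alpha$ splits at both, and $a_w=0$, $\chi_w=0$.

Let $\lambda=\kappa(z)$ with $P(z)=0$, and put $a'=a_\lambda-(\chi,z)\in\Br(\lambda)$. Then $\cores a'=ma-(\chi,\bar u)=0$. The class $a'$ vanishes above every $w\notin S$ and above the exceptional real places. Above each other place there is at most one non-complex place of $\lambda$, so $a'$ vanishes there too. Thus $a'=0$.

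Let $L/K$ be unramified with residue field $\lambda$. The norm is surjective on principal units, so $z$ lifts to a unit $\tilde z$ of norm $u$. Then $g=-\tilde z\pi$ has norm $f$, and $\alpha_L=(\chi,-g)$. If $\chi$ has order $e$, then the field $L[T]/(T^e+g)$ splits $\alpha$, and $g$ is the norm of $-T$. Hence $f\in N_\alpha(K)$.

\smallskip\emph{Case 3: $\kappa$ is global of characteristic $p$, and $\alpha$ is $p$-primary and wild.} We induct on the order of $\alpha$ modulo tame classes. Let $U^1$ be the group of principal units.

We first show that $N_\alpha(K)\not\subset U^1K^{*p}$. Take a unit $t$ with $\bar t\notin\kappa^p$. The maximal unramified extension of $K(t^{1/p^\infty})$ is henselian and discretely valued with algebraically closed residue field, so its Brauer group is zero. Hence $\alpha$ is split by a finite extension of ramification index $1$. Its residue field is $\lambda^{1/p^j}$ for some $j$ and some separable $\lambda/\kappa$. The norms of its units therefore reduce to $N_{\lambda/\kappa}(\lambda^*)$. This group contains an element of valuation $1$ at a place split in $\lambda$, so it is not contained in $\kappa^p$.

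A group is generated by the complement of any proper subgroup. So it suffices to treat $f=u(-\pi)^m\in R_\alpha(K)$ with $f\notin U^1K^{*p}$. Then $\gamma\mapsto\partial(f\cup\gamma)$ maps the tame $p$-torsion classes onto $\Br(\kappa)[p]$. This is clear from \eqref{res} if $p\nmid m$. Otherwise $\kappa(\bar u^{1/p})=\kappa^{1/p}$, so every element of $\Br(\kappa)[p]$ has the form $(\chi,\bar u)$ with $p\chi=0$ \cite[\S9.1]{GS}.

Let $\alpha'$ be a multiple of $\alpha$ of order $p$ modulo tame classes. The groups $\Br(\kappa)$ and $H^1(\kappa,\Q/\Z)$ are $p$-divisible. So $\alpha'$ is congruent modulo tame classes to a class $\beta$ of order $p$. By the surjectivity just proved, we may arrange that $f\cup\beta=0$. By (Q3), $\beta$ has index $p$. By (Q2), $f=N_{L/K}(g)$ for a field $L$ of degree $p$ that splits $\beta$.

Since $\beta$ is wild, the residue extension of $L/K$ is trivial or purely inseparable. For a place $w$ of $\kappa$, let $K_w$ be the henselization of $K$ at the composite valuation. Then $L\otimes_KK_w$ is a field, and $H^3(K_w)[p]\ne0$ by \eqref{res}. Lemma \ref{line} shows that $g\cup\alpha$ vanishes over $L\otimes_K K_w$. Thus $\partial(g\cup\alpha)$ is locally zero everywhere, and $g\cup\alpha=0$. As $\alpha'_L$ is tame, induction and Case 2 give $g\in N_\alpha(L)$.
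\end{proof}

\begin{proof}[Proof of Proposition \ref{local}(b)]
Here $K$ is as in (Q3), and $\kappa$ is a local field or the henselization of a global field at a finite place. We claim that every class $\gamma$ of prime order $\ell$ has index $\ell$ and satisfies $K^*\cup\gamma\ne0$.

If $\gamma=a+(\chi,\pi)$ is tame, then an unramified extension of degree $\ell$ that splits $\chi$ also splits $a$. The second assertion follows from \eqref{res} and local class field theory. If $\gamma$ is wild, then it has index $\ell$ by (Q3). Take $a\in\Br(\kappa)$ of order $\ell$. By (Q3), some uniformizer $g$ is a reduced norm for $\gamma+a$. Hence $g\cup\gamma=-g\cup a\ne0$. This proves the claim.

The claim holds over every finite extension of $K$. By induction, period equals index over these fields. By the claim and Lemma \ref{line}, the group $K^*\cup\alpha$ is cyclic of order $\per\alpha$ for every $\alpha$.

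We now follow Wang \cite{Wa}. Let $a\in A$ have reduced norm $1$. By (Q1) and a Sylow argument, we may assume that $A$ is a division algebra of degree $\ell^r$, and that $a$ lies in the centralizer $A'$ of a cyclic subfield $L/K$ of degree $\ell$. We induct on $r$. Let $\sigma$ generate $\operatorname{Gal}(L/K)$, and put $\alpha=[A]$. By Hilbert 90, $\Nrd_{A'}(a)=\sigma(u)/u$ for some $u\in L^*$.

The group $L^*\cup\alpha_L$ has order $\ell^{r-1}$. Its subgroup $K^*\cup\alpha_L$ corestricts onto $\ell(K^*\cup\alpha)$, which has the same order. So the subgroup is the whole group. After multiplying $u$ by an element of $K^*$, we therefore have $u\cup\alpha_L=0$. By (a), $u=\Nrd_{A'}(b)$ for some $b$. Choose $t\in A^*$ inducing $\sigma$ on $L$. Then $tbt^{-1}b^{-1}$ and $a$ have the same reduced norm in $A'$. Since $SK_1(A')=0$ by induction, $a$ is a product of commutators.
\end{proof}

\section{Two approximation theorems}\label{approx}

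Fix $f\in F^*$ and central simple $F$-algebras $A$ and $D$, with classes $\alpha$ and $\beta$. Let $A$ have degree $n$ and let $D$ have prime degree $\ell$.

\subsection*{The bad valuations}
By Tsen's theorem there is a finite Galois extension $k'\ne k$ of $k$ such that $k'(C)$ splits $A$ and $D$. Let $h\in\fo[T]$ be the minimal polynomial of an integral generator of $k'$. It has no root in $F$. Let $c$ be the square of the resultant of $h$ and $h'$.

Give the set of valuations of $F$ the constructible topology. It is compact Hausdorff, and the sets $\{v:v(x)\ge0\}$ are open and closed. So
\[
V=\{v: v(h(x))\le v(c)\text{ for all }x\in F\}
\]
is compact. If $v(h(x))>v(c)$, then $v(x)\ge0$ and $v(h(x))>2v(h'(x))$, so $h$ has a root in $F_v$. Thus $F_v$ splits $A$ and $D$ for $v\notin V$. For $v\in V$ and $x\in F^*$, considering the sign of $v(x)$ gives
\begin{equation}\label{bound}
v\bigl(c/h(x)\bigr)\ge0,\qquad v\bigl(cx/h(x)\bigr)\ge\max\{v(x),-v(x)\}.
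\end{equation}

Choose bases of $A$ and $D$ that contain $1$. Let $\Xi\subset F^*$ be the finite set consisting of $f,c,n,\ell$, the nonzero structure constants, and the determinants of $A\otimes A^{\rm op}\to\operatorname{End}A$ and $D\otimes D^{\rm op}\to\operatorname{End}D$. Put
\[
\delta=\prod_{x\in\Xi}\frac{cx}{h(x)},\qquad B=\{v\in V:v(\delta)>0\}.
\]
The set $B$ is compact. By \eqref{bound}, $-v(\delta)\le v(x)\le v(\delta)$ for $x\in\Xi$ and $v\in V$. So for $v\in V\setminus B$, the algebras $A$ and $D$ extend to Azumaya algebras over $O_v$. Consequently \emph{$F_v$ splits $A$ and $D$ for every residually algebraic $v\notin B$.}

\begin{lemma}\label{crit}
Let $L/F$ be finite and $g\in L^*$. Suppose that $v(g-1)\ge3v(\delta)$ for every valuation $v$ of $L$ lying over $B$. If $\alpha_L$ is indefinite, then $g\cup\alpha_L=0$. The same holds for $\beta$.
\end{lemma}

\begin{proof}
Over $B$, Hensel's lemma shows that $g$ is an $n$-th power and an $\ell$-th power in $L_v$. At the other residually algebraic valuations the algebras split. Now apply (H) to $L$.
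\end{proof}

\subsection*{Bounded functions}
For a compact $Z\subset B$, let $O(Z)$ be the ring of those $x\in F$ for which there is an integer $N$ with $v(x)\ge-Nv(\delta)$ for all $v\in Z$. For $x\in O(Z)$ and $v\in Z$ put
\[
|x|_v=\inf\{2^{-r}:r\in\Q,\ v(x)\ge rv(\delta)\},\qquad \|x\|_Z=\max_{v\in Z}|x|_v .
\]
Then $|\cdot|_v$ is a multiplicative ultrametric seminorm with $|\delta|_v=1/2$, and $v\mapsto|x|_v$ is continuous. Note that $v(x)\ge0$ implies $|x|_v\le1$, and that $|x|_v<1$ implies $v(x)>0$.

Let $\hO(Z)$ be the separated completion of $O(Z)$. Put $O=O(B)$ and $\hO=\hO(B)$. The elements of $\Xi$ are units in $O$. So the chosen bases span Azumaya $O$-algebras $\cA$ and $\cD$.

The norm of a matrix over $\cA$ or $\cD$ is the largest norm of an entry in its regular representation. This norm is submultiplicative and bounds the eigenvalues. Hence
\begin{equation}\label{nrd}
|\Nrd(1+\eta)-1|_v\le|\eta|_v\qquad\text{if }|\eta|_v\le1 .
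\end{equation}
We write $SL_r$ for the matrices of reduced norm $1$, and $E_r$ for the group generated by the elementary matrices. If $B$ is empty, then $O=F$, all norms are $0$, and Propositions \ref{P1} and \ref{P2} below are trivial. So we assume $B\neq\emptyset$ for the rest of this section.

\begin{lemma}\label{basic}
For $x\in F$ put $e(x)=h(0)/h(x)$.
\begin{enumerate}
\item[(a)] The elements $e(x)$ and $xe(x)$ lie in $O$ and have norm at most $2$. For $x\in O(Z)$ and $v\in Z$, we have $|1-e(x)|_v\le2|x|_v$ if $|x|_v\le1$, and $|e(x)|_v\le|x|_v^{-1}$ if $|x|_v>1$.
\item[(b)] $O$ is dense in $\hO(Z)$.
\item[(c)] $O$ is a Dedekind domain (possibly a field) with fraction field $F$. Every $u\in O$ with $\|u-1\|_B<1$ is a unit.
\item[(d)] Let $m\in\{n,\ell\}$. Every $u\in\hO(Z)$ with $\|u-1\|_Z<1/4$ has an $m$-th root $\lambda$ with $\|\lambda-1\|_Z\le4\|u-1\|_Z$.
\end{enumerate}
\end{lemma}

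\begin{proof}
(a) Use \eqref{bound} and $|c|_v\ge1/2$, together with $|h(x)|_v=|x|_v^{\deg h}$ for $|x|_v>1$.

(b) For $x\in O(Z)$, the elements $x\,e(\delta^Nx)$ lie in $O$ and tend to $x$ on $Z$, by (a).

(c) By \eqref{bound}, the ring $\bigcap_{v\in B}O_v$ has fraction field $F$. Choose a finitely generated $\fo$-subalgebra $\Lambda$ of it that contains $\delta$ and has fraction field $F$. Then $\dim\Lambda\le2$, and $\delta$ lies in every maximal ideal of $(1+\delta\Lambda)^{-1}\Lambda$. So $(1+\delta\Lambda)^{-1}\Lambda[1/\delta]$ is a noetherian subring of $O$ of dimension at most $1$. The ring $O$ is integrally closed, so it is Dedekind by Krull--Akizuki. Finally, if $\|u-1\|_B<1$, then $v(u)=0$ on $B$.

(d) Use the binomial series and $m^{2i}\binom{1/m}{i}\in\Z$.
\end{proof}

\subsection*{First approximation theorem}
We will glue local solutions along thin annuli, using the following lemma.

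\begin{lemma}\label{annulus}
Let $Z\subset B$ be compact and $x\in O$. Put
\[
W=\{v\in Z:v(x)>0,\ |x|_v=1\},\qquad Z_M=\{v\in Z:1/8\le|x^M|_v\le1/2\}.
\]
Then $W$ is a finite set of valuations of rank two, and $O(W)=F$. Suppose that $s\in GL_2(A)$ satisfies $\|\Nrd(s)-1\|_W<2^{-6}$. Then for all large $M$, the matrix $s$ has coordinates in $O(Z_M)$, and there is $E\in E_2(\cA)$ with $\|sE-1\|_{Z_M}\le1/16$.
\end{lemma}

\begin{proof}
For $w\in W$, the positive value $w(x)$ is infinitesimal with respect to $w(\delta)$. So $w$ is the composite of a divisorial valuation $y$, with $y(x)=0$ and $y(\delta)>0$, and of a finite place of the residue field at which $\bar x$ vanishes. For each $y$ there are finitely many such places.

If $y$ is trivial on $k$, then it is one of the finitely many zeros of $\delta$ on $C$. Otherwise $\bar x$ is transcendental over the prime field, so $y$ extends the Gauss valuation of $k(x)$ at a prime of $k$. Each Gauss valuation has finitely many extensions, and for almost all primes $\delta$ is a unit at all of them. Hence $W$ is finite, and $O(W)=F$.

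The compact sets $\{v\in Z:v(x)>0,\ |x^M|_v\ge1/8\}$ contain $Z_M$ and decrease to $W$. So every neighbourhood of $W$ contains $Z_M$ for large $M$. In particular we may assume $W\ne\emptyset$.

Let $R=\bigcap_{w\in W}O_w$. This is a semilocal ring with $R[1/\delta]=F$. Let $\mathfrak r$ be its radical. Its henselization along $\mathfrak r$ is $R^h=\prod_wO_w^h$, and $R^h[1/\delta]=\prod_wF_w$. If $u\in R$, then $v(u)\ge0$ near $W$, so $\|u\|_{Z_M}\le1$ for large $M$. If $u\in\mathfrak r$, then for some $j\ge1$ the inequality $jv(u)\ge v(x)$ holds on $W$, hence near $W$. So $\|u\|_{Z_M}<1$ for large $M$.

Let $H=\prod_M\hO(Z_M)\big/\bigoplus_M\hO(Z_M)$ be the ring of germs of sequences. Let $H^+$ and $I$ consist of the germs whose terms have norm $\le1$ and $<1$ respectively. In each $\hO(Z_M)$, the closed and open unit balls form a henselian pair, by Newton's method. Henselian pairs are stable under products and filtered colimits, so $(H^+,I)$ is henselian. We have just constructed a map $(R,\mathfrak r)\to(H^+,I)$. It extends to $R^h\to H^+$, and then to an $F$-algebra map $\psi:\prod_wF_w\to H$.

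Since $w(\Nrd(s)-1)\ge6w(\delta)$ and $w(n)\le w(\delta)$ on $W$, Hensel's lemma gives $\lambda\in1+\delta^4R^h$ with $\lambda^n=\Nrd(s)$. By Proposition \ref{local}(b) and the theory of the Dieudonn\'e determinant,
\[
s^{-1}\operatorname{diag}(\lambda,1)\in E_2\Bigl(A\otimes_F\prod_wF_w\Bigr).
\]
Apply $\psi$. For large $M$ we obtain $\widehat E\in E_2(\cA\otimes_O\hO(Z_M))$ such that $s\widehat E=\operatorname{diag}(\lambda_M,1)$ and $\|\lambda_M-1\|_{Z_M}\le1/16$. Now approximate the elementary factors of $\widehat E$, using Lemma \ref{basic}(b).
\end{proof}

\begin{prop}\label{P1}
If $f\in R_\alpha(F)$, then for every $\varepsilon>0$ there is $a\in M_2(\cA)\cap GL_2(A)$ with $\|\Nrd(a)/f-1\|_B<\varepsilon$.
\end{prop}

\begin{proof}
For $a\in M_2(\cA)\cap GL_2(A)$ define the open set
\[
\Omega_a=\{v\in B:|\Nrd(a)/f-1|_v<1/4\}.
\]
On a compact subset of $\Omega_a$, the error $|\Nrd(a)/f-1|$ can be made arbitrarily small. For this, multiply $a$ by $\operatorname{diag}(\lambda,1)$, where $\lambda\in O$ approximates $(f/\Nrd a)^{1/n}$; this is possible by Lemma \ref{basic}(b,d). So it suffices to find $a$ with $\Omega_a=B$.

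\emph{The sets $\Omega_a$ cover $B$.} Let $v\in B$, and let $y$ be its coarsening of rank one (possibly $y=v$). If $y(\delta)>0$, then $\hO(\{v\})$ is the completion of $F$ at $y$. There $f$ is a reduced norm, by Proposition \ref{local}(a). If $y(\delta)=0$, then $\hO(\{v\})$ is the completion of the residue field of $y$ at a finite place. There $f$ is nonzero, and every nonzero element is a reduced norm from $\cA\otimes\hO(\{v\})$. In both cases, Lemma \ref{basic}(b) gives $a$ with $v\in\Omega_a$.

\emph{Every compact $Z\subset\Omega_a\cup\Omega_b$ lies in a single $\Omega_{a'}$.} Put $x_0=(\Nrd(a)/f-1)/\delta^2$, so that $\Omega_a=\{|x_0|<1\}$. The set $Z\setminus\Omega_b$ is a compact subset of $\Omega_a$. So for large $i$, the element $x=x_0^i/\delta$ satisfies
\[
Z_a:=Z\cap\{|x|\le1\}\subset\Omega_a,\qquad Z_b:=Z\cap\{|x|\ge1/2\}\subset\Omega_b .
\]
Keep $x$ fixed, and modify $a$ and $b$ so that their errors on $Z_a$ and $Z_b$ respectively are less than $2^{-6}$. The set $W$ of Lemma \ref{annulus} lies in $Z_a\cap Z_b$. So that lemma applies to $s=a^{-1}b$, and gives $M$ and $E$. Put
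\[
e_N=e\bigl((x^M/\delta^2)^N\bigr),\qquad a_N=e_Na+(1-e_N)\,bE\in M_2(\cA).
\]
We check the error of $a_N$ on three pieces of $Z$.
\begin{itemize}
\item On $Z\cap\{|x^M|\le1/8\}\subset Z_a$, the matrices $a_N$ tend uniformly to $a$.
\item On $Z\cap\{|x^M|\ge1/2\}\subset Z_b$, they tend uniformly to $bE$, and $\Nrd(bE)=\Nrd(b)$.
\item On $Z_M\subset Z_a$ we have $a_N=a(1+\eta)$, where $\eta=(1-e_N)(sE-1)$ has norm at most $1/8$. By \eqref{nrd}, the error is at most $1/8$.
\end{itemize}
Hence $Z\subset\Omega_{a_N}$ for large $N$.

Finally, take a finite cover $B=\Omega_{a_1}\cup\dots\cup\Omega_{a_m}$. If $m\ge2$, apply the last step to $Z=B\setminus\bigcup_{i\ge3}\Omega_{a_i}$. This gives a cover by $m-1$ sets, and we conclude by induction.
\end{proof}

\subsection*{Second approximation theorem}

\begin{prop}\label{P2}
Let $u\in O\cap\Nrd(D^*)$ satisfy $\|u-1\|_B<2^{-5}$. Then for some $r$ there is $a\in GL_r(\cD)$ with $\Nrd(a)=u$ and $\|a-1\|_B<1/8$.
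\end{prop}

\begin{proof}
Let $O'=O[T]/(T^\ell-u)$. It is \'etale over $O$, because $\ell$ and $u$ are units. For $R=O$ or $R=O'$ we have the localization sequence \cite{Qu}
\[
\bigoplus_\fp K_1(\cD\otimes R/\fp)\to K_1(\cD\otimes R)\to K_1(D\otimes_OR)\to\bigoplus_\fp K_0(\cD\otimes R/\fp),
\]
where $\fp$ runs over the primes of height one. The component of the last map at $\fp$ is a nonzero rational multiple of $\ord_\fp\circ\Nrd$. Taking $R=O$ gives $a_0\in GL_r(\cD)$ with $\Nrd(a_0)=u$. Then
\[
s=a_0\operatorname{diag}(T^{-1},1,\dots,1)\in SL_r(\cD\otimes O').
\]
By Lemma \ref{basic}(d), $u$ has an $\ell$-th root $\lambda\in\hO$ with $\|\lambda-1\|_B<1/8$. Map $O'$ to $\hO$ by $T\mapsto\lambda$, and let $\hat s$ be the image of $s$. It suffices to show that, after increasing $r$, the matrix $\hat s$ is a limit of matrices $t\in SL_r(\cD)$. Indeed, $a=t^{-1}a_0$ then has reduced norm $u$ and tends to $\operatorname{diag}(\lambda,1,\dots,1)$.

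The matrices that are stably such limits form a group. This group contains the elementary matrices over $\cD\otimes\hO$. So being such a limit depends only on the class in $K_1(\cD\otimes\hO)$; we call these classes \emph{approximable}.

By Wang's theorem, $s$ is trivial in $K_1(D\otimes_OO')$. So its class comes from the groups $K_1(\cD\otimes O'/\fp)$. The algebra $\cD\otimes O'/\fp$ is split or is a division algebra of degree $\ell$, and $\ell$ is invertible in it. Hence its $K_1$ is generated by the transfers of elements $z\in\kappa^*$, where $\kappa$ is a field factor of a monogenic maximal \'etale subalgebra. It remains to show that each such $z$ gives an approximable class.

Lift the generator of the subalgebra to $\cD\otimes O'$, working over the factor of $O'$ to which $\fp$ belongs. Let $S$ be the integral closure of that factor in the \'etale algebra generated by the lift over its fraction field. Then $S$ is finite projective over $O$, and is a product of Dedekind domains. The discriminant of the lift is a unit at $\fp$, so $\kappa$ is a residue field of $S$ above $\fp$.

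The algebra $\cD\otimes S$ is generically split, hence split. Let $P$ be a $\cD\otimes S$-module that is projective of rank $\ell$ over $S$. The exact functor $P\otimes_S-$ induces a transfer $K_1(S)\to K_1(\cD\otimes O')$, compatible with the localization sequences. So the class given by $z$ is the transfer of the image of $z$ under $\kappa^*\to K_1(S)$. That image is generically trivial, so it is represented by some $Y\in SL_j(S)$.

Our class in $K_1(\cD\otimes\hO)$ is therefore that of $Y$ acting on $P^j\otimes_{O'}\hO$. Since $O'/O$ is \'etale, $S\otimes_{O'}\hO$ is a direct factor of $\widehat S=S\otimes_O\hO$. Extend $Y$ by the identity on the other factor. This gives $\widehat Y\in SL_j(\widehat S)$, whose action on $P^j\otimes_O\hO$ has the same class.

Now $SL_j(S)$ is dense in $SL_j(\widehat S)$. Indeed, approximate by a matrix in $M_j(S)$. The norm to $O$ of its determinant is close to $1$, so the determinant is a unit by Lemma \ref{basic}(c), and we may divide the first row by it.

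Finally, write $P^j\oplus P'=\cD^{r'}$ as $\cD$-modules. An element of $SL_j(S)$, extended by the identity on $P'$, acts with reduced norm $N_{S/O}(\det)=1$. Hence the class of $\widehat Y$ is approximable.
\end{proof}

\section{Proof of Theorem \ref{A}}

\begin{lemma}\label{key}
Let $\alpha,\beta\in\Br(F)$ be indefinite, with $\beta$ of prime index. Then $Q_\alpha(F)$ is generated by the norms of the groups $Q_\alpha(L)$, where $L$ runs over the finite extensions of $F$ that split $\beta$.
\end{lemma}

\begin{proof}
Let $f\in R_\alpha(F)$, and use the notation of \S\ref{approx}. By Proposition \ref{P1}, $f$ is congruent modulo $N_\alpha(F)$ to some $u\in O$ with $\|u-1\|_B<2^{-5}$. By Lemma \ref{crit}, $u\cup\beta=0$. So $u\in\Nrd(D^*)$ by (Q2).

Take $a$ as in Proposition \ref{P2}, and factor its reduced characteristic polynomial into irreducibles as $\prod P_i^{m_i}$. Let $L_i=F(g_i)$ with $P_i(g_i)=0$. Then $u=\prod N_{L_i/F}(g_i^{m_i})$. The entries of $\delta^{-3}(a-1)$ in the regular representation are integral at every $v\in B$, and hence so are its eigenvalues. So $g_i\in R_\alpha(L_i)$ by Lemma \ref{crit}.

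The generalized eigenspace for $g_i$ is a $D\otimes L_i$-module of reduced dimension $m_i$. Hence $d_i=\ind\beta_{L_i}$ divides $m_i$. Let $L_i'/L_i$ be a splitting field of $\beta$ of degree $d_i$. Then $u=\prod N_{L'_i/F}(g_i^{m_i/d_i})$, as required.
\end{proof}

The next two lemmas deal with orderings.

\begin{lemma}\label{real}
For any $\alpha\in\Br(F)$, the group $Q_\alpha(F)$ is generated by the norms of the groups $Q_\alpha(L)$, where $L$ runs over the finite extensions of $F$ with $\alpha_L$ indefinite.
\end{lemma}

\begin{proof}
We may assume that $F$ is formally real. Apply Proposition \ref{P1}, with $D$ split. It shows that a given class in $Q_\alpha(F)$ has a representative $u$ with $1/u=1+\delta^6y$, where $v(y)\ge0$ on $B$. Put $x=2/(1+\delta^6(1+y^2))$, and let $g$ be a root of $T^2-xT+u$. Since $(g-1)^2=(x-2)g+(1-u)$, we have $v(g-1)\ge3v(\delta)$ over $B$.

At an ordering with $u>0$ we have $x^2<4u$, because $(1+\delta^6(1+y^2))^2>1+\delta^6y$. So $u<0$ at every ordering of $F(g)$. As $u\cup\alpha=0$, it follows that $\alpha$ is indefinite over $F(g)$. By Lemma \ref{crit}, $g\in R_\alpha(F(g))$. Finally, $u$ is the norm of $g$ if $g\notin F$, and is the product of the two roots otherwise.
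\end{proof}

\begin{lemma}\label{symbols}
If $\mu_\ell\subset F$, then every indefinite $\gamma\in\Br(F)[\ell]$ is a sum of indefinite symbols.
\end{lemma}

\begin{proof}
By (Q2) we may assume that $F$ is formally real, so that $\ell=2$. Let $\iota$ be a real place of $k$. By (Q4), $\gamma$ is split by $k'(C)$ for some finite extension $k'$ of $k$ inside the real closure at $\iota$. Choose an element of $k'$ that is negative at the given real place of $k'$ and positive at the others. Its norm to $k$ lies in $N_\gamma(F)$ and is negative exactly at $\iota$.

Multiplying these norms, we obtain a totally negative $b\in k^*$ with $b\cup\gamma=0$. By the exact sequence of a quadratic extension, $\gamma$ is a corestriction from $H^2(F(\sqrt b),\Z/2)$. By (Q2) and the Bass--Tate lemma \cite[\S7.2]{GS}, this group is generated by the symbols $(x,y)$ with $x\in F^*$. Their corestrictions $(x,Ny)$ are indefinite, because $Ny$ is totally positive.
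\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We must show that $Q_\alpha(F)=0$. By (Q1) we may assume that $\alpha$ is $\ell$-primary and $\mu_\ell\subset F$. By Lemma \ref{real} we may assume that $\alpha$ is indefinite. These properties persist in finite extensions.

For some $r,m\ge0$, the class $\ell^r\alpha$ is a sum of $m$ indefinite symbols of degree $\ell$; for example, take $r$ large and $m=0$. We induct on $(r,m)$ in lexicographic order, for all fields $F$ at once. If $m>0$, apply Lemma \ref{key} to the first symbol, or discard that symbol if it is zero. This reduces us to $(r,m-1)$. If $m=0$ and $r>0$, apply Lemma \ref{symbols} to $\ell^{r-1}\alpha$. This reduces us to some $(r-1,m')$. If $r=m=0$, then $\alpha=0$ and there is nothing to prove.
\end{proof}

\section{Chow groups}

We use the following known facts. Let $Y$ be a Severi--Brauer variety of degree $n$ and class $\gamma$ over a field $E$. For $0\le j<n$, extension of scalars to $\bar E$ defines degree maps $CH^j(Y)\to\Z$ and $H^j(Y,\mathcal K_{j+1})\to E^*$. By transfer, their images contain $(\ind\gamma)\Z$ and $N_\gamma(E)$ respectively, and the kernel of the first is killed by $n$.
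\begin{itemize}
\item[(S1)] The degree map identifies $CH_0(Y)$ with $(\ind\gamma)\Z$ (Panin; see \cite{CM}).
\item[(S2)] The degrees of elements of $CH^1(Y)$ lie in $(\per\gamma)\Z$. Those of elements of $H^1(Y,\mathcal K_2)$ lie in $R_\gamma(E)$ \cite{Me}.
\item[(S3)] If $\per\gamma=\ind\gamma$, then the graded group of the topological filtration on $K_0(Y)$ is torsion-free \cite{Kar}.
\item[(S4)] On any smooth variety, the kernel of the surjection $CH^j\to\operatorname{gr}^jK_0$ is killed by $(j-1)!$ \cite[Example 15.3.6]{Fu}.
\end{itemize}
The difference $\xi$ of the two hyperplane classes on $Y\times Y$ is defined over $E$. The correspondence $\xi^{n-j}$ maps $CH^j$ to $CH^1$ and $H^j(\mathcal K_{j+1})$ to $H^1(\mathcal K_2)$, and it multiplies degrees by $j-n$. So (S2) gives
\begin{equation}\label{deg}
\deg CH^j(Y)\subset\per(j\gamma)\Z,\qquad \deg H^j(Y,\mathcal K_{j+1})\subset R_{j\gamma}(E).
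\end{equation}

For a Severi--Brauer scheme $X\to C$ with class $\alpha\in\Br(C)$, we use, as in \cite{GA}, the localization sequence
\begin{equation}\label{loc}
H^{d-1}(X_\eta,\mathcal K_d)\to\bigoplus_{y}CH^{d-1}(X_y)\to CH^d(X)\to CH^d(X_\eta)\to0 .
\end{equation}
Here $y$ runs over the closed points of $C$. On degrees, the first map is $f\mapsto\dv f$; this can be checked over $\bar k$, where $X$ is a projective bundle. Period equals index over each field $k(y)$. Taking $d=n$ and using (S1) and (Q1), we obtain, as in \cite{Fr},
\begin{equation}\label{pic}
CH_0(X)\simeq\Pic_\alpha(C):=\Bigl(\bigoplus_y(\ind\alpha_y)\Z\Bigr)\Big/\dv N_\alpha(F).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
Let $U=C\setminus\Sigma$ be a dense open set over which $X$ is a Severi--Brauer scheme. Let $G$ be the group of $f\in F^*$ that are units at $\Sigma$ and satisfy $\ord_yf\in(\ind\alpha_y)\Z$ for all $y\in U$. The latter condition says exactly that $f\cup\alpha$ is unramified on $U$. If $\Sigma=\emptyset$, then $CH_0(X/C)=G/k^*N_\alpha(F)$ by \eqref{pic}. So Theorem \ref{A} gives the stated formula.

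In general, for $f\in G$, the divisor $\dv f$ lifts to a zero-cycle on $X_U$. By (S1), the lift is unique up to rational equivalence in the fibres. This defines a homomorphism $G\to CH_0(X/C)$. It kills $k^*$, and it is surjective by the moving lemma.

It also kills every $f\in G\cap N_\alpha(F)$. To see this, write $f=\Nrd(a)$ with $a\in GL_2(A)$ and $[A]=\alpha$. Over the completion at $y\in\Sigma$, elementary operations bring $a$ to the form $\operatorname{diag}(b,1,\dots,1)$ over the local division algebra. The element $b$ is integral, since its reduced norm $f$ is a unit. Approximate these operations over $F$, and then multiply by a general element of $SL_2(A)$ close to $1$ at $\Sigma$. So we may assume that the reduced characteristic polynomial $P$ of $a$ is separable and integral at $\Sigma$. The \'etale algebra $F[T]/(P)$ splits $\alpha$, so the normalization of $C$ in it maps to $X$ over $C$. The function $T$ has norm $f$ and is a unit above $\Sigma$. Hence the image of $\dv T$ is a rationally trivial lift of $\dv f$ supported over $U$.

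By Theorem \ref{A}, $CH_0(X/C)$ is therefore a quotient of $(G\cup\alpha)/(k^*\cup\alpha)$. Put $m=\per\alpha$. By (F), it suffices to show that, after scaling each $f\in G$ by a suitable constant, the residues $\partial_y(f\cup\alpha)\in\Br(k(y))[m]$ for $y\in\Sigma$ take only finitely many values. This is clear if $k$ is local.

Let $k$ be a number field. Choose a ring of $S$-integers $\fo_S$ that is principal and contains $1/m$. Take $S$ so large that $C$ extends to a smooth projective $\mathcal C$ over $\fo_S$, the closure $\overline\Sigma$ is \'etale over $\fo_S$, and $\alpha$ extends to $\mathcal C\setminus\overline\Sigma$. Scale $f$ so that it is a unit at the generic point of each closed fibre. Then $f\cup\alpha$ has zero residue along every prime divisor of $\mathcal C$ outside $\overline\Sigma$. The residue maps form a complex \cite[\S1]{K86}. So for $y\in\Sigma$, the class $\partial_y(f\cup\alpha)$ has invariant zero at all finite places not above $S$. Only finitely many $m$-torsion classes have this property.

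The assertion about $CH_0(X)$ now follows from the Mordell--Weil theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(1)]
The integer $(d-1)!$ is prime to $n$. By (S3) and (S4), the groups $CH^{d-1}(X_y)$ are torsion-free. Likewise $CH^d(X_\eta)$ is finitely generated, since $K_0(X_\eta)$ is \cite[\S8]{Qu}, and it is torsion-free if $\per\alpha=\ind\alpha$.

Since $d-1$ is prime to $n$, the inclusions \eqref{deg} and Theorem \ref{A} give
\[
CH^{d-1}(X_y)\simeq(\ind\alpha_y)\Z,\qquad \deg H^{d-1}(X_\eta,\mathcal K_d)=N_\alpha(F).
\]
By \eqref{loc} and \eqref{pic}, the kernel of $CH^d(X)\to CH^d(X_\eta)$ is $\Pic_\alpha(C)\simeq CH_0(X)$. Over $\bar k$, the corresponding kernel is $\Pic(C_{\bar k})$. As $\Pic(C)$ injects into $\Pic(C_{\bar k})$, the kernel of the map between these two groups is $CH_0(X/C)$. The group $CH^d(X)'$ is torsion, so we obtain the exact sequence. Its terms are finite by Theorem \ref{B}.
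\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(2)]
Let $\cA$ now denote the Azumaya algebra of $X$ on $C$. By Quillen \cite[\S8]{Qu}, $K_0(X)=\bigoplus_{j=0}^{n-1}K_0(C,\cA^{\otimes j})$. By localization, $K_0(C,\cA^{\otimes j})$ is an extension of $\Z$ by $\Pic_{j\alpha}(C)$. The latter group is finitely generated by \eqref{pic} and Theorem \ref{B}. So $K_0(X)$ is finitely generated.

Over some finite extension $k'/k$, the scheme $X$ becomes a projective bundle, and so has finitely generated Chow groups. The kernel of $CH^d(X)\to CH^d(X_{k'})$ is killed by $[k':k]$. Hence it suffices to show that $CH^d(X)\otimes\Z_{(\ell)}$ is finitely generated for each prime $\ell$. By transfer, we may replace $C$ by a finite cover of degree prime to $\ell$. So we may assume that $\ind\alpha=\ell^r$ with $r\ge0$.

Write $X=\mathbb P(\mathcal E)$ for a twisted vector bundle $\mathcal E$ of rank $n$. If $n>\ell^r$, saturate a simple subobject of its generic fibre to get a subbundle $\mathcal E'$ of rank $\ell^r$. The complement of $\mathbb P(\mathcal E')$ in $X$ is an affine bundle over $\mathbb P(\mathcal E/\mathcal E')$. So there is an exact sequence
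\[
CH^{d-n+\ell^r}(\mathbb P(\mathcal E'))\to CH^d(X)\to CH^d(\mathbb P(\mathcal E/\mathcal E'))\to0 .
\]
The three codimensions are congruent modulo $\ell^r$. By induction on $n$, we may therefore assume $n=\ell^r$. The case $d\le\ell$ follows from (S4) and the finite generation of $K_0(X)$. The case $d=n$ is Theorem \ref{B}. Only the case $n=4$, $d=3$ remains.

In that case $CH^3(X_\eta)\simeq\Z$ by (S1). By (S3), (S4) and \eqref{deg}, the degree embeds $CH^2(X_y)$ in $\ind(2\alpha_y)\Z$. We claim that the group $I=\deg H^2(X_\eta,\mathcal K_3)$ contains $N_{2\alpha}(F)$. Given this, \eqref{loc} shows that the kernel of $CH^3(X)\to CH^3(X_\eta)$ is a subquotient of $\Pic_{2\alpha}(C)$. So it is finitely generated.

To prove the claim, note that $I$ contains the norms from every finite $E/F$ with $\ind\alpha_E\le2$, because $X_\eta\otimes E$ contains a twisted line. Let $f\in N_{2\alpha}(F)$. Then $f^2\cup\alpha=0$. By Theorem \ref{A}, $f^2=\Nrd(a)$ for some $a\in\cA_\eta$. After multiplying $a$ by a general element of reduced norm $1$, we may assume that its eigenvalues $a_1,\dots,a_4$ are distinct and satisfy $a_ia_j\ne-f$ for $i<j$.

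Let $E$ be the \'etale $F$-algebra of degree $6$ given by the unordered pairs of eigenvalues. Over each factor of $E$, the characteristic polynomial of $a$ has a quadratic factor, so the index of $\alpha$ is at most $2$. Thus $I$ contains $N_{E/F}(E^*)$. It contains $F^{*4}$ and $F^{*6}$, hence all squares. Let $e_i$ be the elementary symmetric functions of the eigenvalues. Pairing complementary pairs and using $a_1a_2a_3a_4=f^2$, we find
\[
N_{E/F}(a_1a_2+f)=f\Bigl(a_1^{-1}\prod_{j=2}^4(a_1a_j+f)\Bigr)^2=f^3(e_3+fe_1)^2 .
\]
Hence $f\in I$.
\end{proof}

\end{document}
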